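\documentclass[12pt,oneside,reqno]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\cM}{\mathcal M}
\newcommand{\cH}{\mathcal H}
\newcommand{\cF}{\mathcal F}
\newcommand{\cP}{\mathcal P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rmax}{rmax}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\core}{core}
\DeclareMathOperator{\tube}{tube}

\begin{document}

\title{Unknotting mean convex surfaces in families}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this article we determine the homotopy type of the space of mean convex surfaces. In $\R^3$, in Gaussian space, and in every orientable three-manifold of nonnegative Ricci curvature, the inclusion of the mean convex domains into the space of all embedded handlebodies is a homotopy equivalence. In every dimension we show that the space of two-convex spheres in Euclidean space is contractible, as conjectured by Buzano, Haslhofer and Hershkovits.
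\end{abstract}
\maketitle

\section{Introduction}

Mean convexity is the condition through which the mean curvature flow is usually brought to bear on isotopy problems. For instance, Mramor \cite{Mra} proved that a self shrinker in $\R^3$ which is compact or has one conical end is unknotted, by pushing it off to a shrinker mean convex surface and flowing. See \cite{MW} for the earlier compact case and \cite{Mra2,CF} for several ends. Such results locate one surface at a time among the isotopy classes. In this article we describe the whole space of compact mean convex surfaces.

Below, a \emph{domain} is compact and connected with smooth nonempty boundary. It is \emph{mean convex} if $H>0$ for the outward normal. Spaces of domains carry the $C^\infty$ topology.

\begin{thm}\label{main}
Let $N$ be an orientable Riemannian $3$-manifold. Let $\cM(N)$ be the space of mean convex domains in $N$ which contain no closed minimal surface, and let $\cH(N)$ be the space of smoothly embedded handlebodies in $N$. Then $\cM(N)\subset\cH(N)$, and the inclusion is a homotopy equivalence.
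\end{thm}

The condition on minimal surfaces is automatic in the cases of most interest. Recall that mean convexity in the Gaussian metric $e^{-|x|^2/4}\delta_{ij}$ on $\R^3$ is shrinker mean convexity, $H-\frac12\langle x,\nu\rangle>0$.

\begin{cor}\label{cor}
Let $N$ be orientable with nonnegative Ricci curvature, or let $N$ be $\R^3$ with the Gaussian metric. Then the inclusion of the space of all mean convex domains into $\cH(N)$ is a homotopy equivalence. In particular:
\begin{enumerate}
\item Two mean convex domains are isotopic through mean convex domains if and only if they are isotopic.
\item The spaces of mean convex spheres and of shrinker mean convex spheres in $\R^3$ are contractible.
\item Two closed embedded self shrinkers in $\R^3$ of the same genus are joined by an isotopy which is shrinker mean convex at all intermediate times.
\end{enumerate}
\end{cor}

In higher dimensions the corresponding condition is \emph{two-convexity}: the two smallest principal curvatures have positive sum. We call a domain \emph{sweepable} if it has a two-convex defining function in the sense of section 2, and write $\cM(N)$ for the space of such domains. In dimension three this is the space above, and in Euclidean space it is the space of all two-convex domains.

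\begin{thm}\label{spheres}
Let $N$ be a Riemannian manifold of dimension $n+1\geq3$, and let $\cM_j(N)\subset\cM(N)$ consist of the domains with first Betti number $j$. Then $\cM_0(N)$ is homotopy equivalent to $N$, and $\cM_1(N)$ is homotopy equivalent to the space of embedded circles in $N$. In particular, the space of two-convex embedded spheres in $\R^{n+1}$ is contractible for every $n\geq2$.
\end{thm}

The last statement was conjectured by Buzano, Haslhofer and Hershkovits \cite{BHH}, who proved with the flow with surgery that this space is path connected. They also found the path components for tori \cite{BHH2}. Mramor \cite{Mra3} obtained a finiteness theorem up to isotopy, and Buzano and Maillot \cite{BM} studied the path components for spheres and Heegaard tori in three-manifolds of nonnegative Ricci curvature. To our knowledge the higher homotopy groups had not been determined. The intrinsic counterpart of our step is the passage from Marques' connectedness theorem for positive scalar curvature metrics \cite{Mar} to the contractibility theorem of Bamler and Kleiner \cite{BK}.

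\medskip

The difficulty with the flow is that surgeries do not depend continuously on the initial surface. We work with defining functions instead. Call a defining function \emph{admissible} if at each critical point its Hessian is positive definite on some hyperplane. This condition does not involve the metric. Let $\cF(N)$ be the space of pairs $(K,\rho)$ of a domain and an admissible defining function, and let $\cP(N)\subset\cF(N)$ be the subspace where $\rho$ is two-convex. The result behind both theorems, shown in section 3, is the following.

\begin{thm}\label{hprinciple}
For every Riemannian manifold $N$ of dimension at least three, the maps $\cM(N)\leftarrow\cP(N)\hookrightarrow\cF(N)$ are weak homotopy equivalences.
\end{thm}

For a single Morse function, the existence of a two-convex surrounding goes back to Lawson and Michelsohn \cite{LM} and Sha \cite{Sha}; see also Wu \cite{Wu}. To treat families we make the surroundings transverse to a fixed gradient flow and then intersect them. The use of regularized maxima for this is borrowed from several complex variables \cite{Dem,CE}.

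In section 4 we compute the homotopy type of $\cF(N)$. For balls and solid tori we use a conformal metric of negative curvature; a link between two-convexity and nonpositive curvature appears already in \cite{Gro,ABB}. For handlebodies in dimension three we induct on the genus, starting from Hatcher's proof of the Smale conjecture \cite{Hat}.

\section{A brief introduction to two-convexity}

Throughout, $N$ has no boundary and need not be complete. The spaces of domains, circles and functions below are metrizable Fr\'echet manifolds, so weak homotopy equivalences between them are homotopy equivalences \cite{Pal}. Compact families in them may be assumed smooth.

A \emph{defining function} of $K$ is a function $\rho\in C^\infty(K)$ with $\rho<0$ in the interior, and $\rho=0$, $d\rho\neq0$ on $\partial K$. A function $u$ is \emph{two-convex} at $x$ if $\tr_P\nabla^2u>0$ for every $2$-plane $P\subset T_xN$. It is \emph{level two-convex} at $x$ if this holds for the planes $P\subset\ker du_x$.

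Two-convexity is an open and convex condition. It implies admissibility, and the regular sublevel sets of a two-convex function have two-convex boundary. Since
\[
\tr_P\nabla^2(\chi\circ u)=\chi'\tr_P\nabla^2u+\chi''|\nabla^Pu|^2,
\]
if $u$ is level two-convex on a compact set then $e^{\Lambda u}$ is two-convex there for large $\Lambda$.

The two-convex defining functions of a sweepable domain form a convex set, and any one of them can be transplanted to nearby domains. A partition of unity therefore shows that $\cP(N)\to\cM(N)$ is a homotopy equivalence. Perturbing an admissible function to a Morse function shows that its domain is a ball with $1$-handles attached.

We will use two devices repeatedly. The first is the \emph{regularized maximum} $\rmax(t_1,\dots,t_k)$, obtained by mollifying $\max$ in each variable with an even kernel supported in $[-\frac1{10},\frac1{10}]$; see \cite[Lemma I.5.18]{Dem}. It is smooth and convex and lies between $\max$ and $\max+\frac1{10}$. An entry which is at least $\frac15$ below another can be dropped, and $\rmax(t)=t$. For $u=\rmax(u_1,\dots,u_k)$ we have
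\begin{equation}\label{rmax}
du=\sum a_i\,du_i,\qquad \nabla^2u\geq\sum a_i\nabla^2u_i,\qquad a_i\geq0,\quad\sum a_i=1.
\end{equation}

The second is a \emph{slow cutoff}. For any $\eta,s_0>0$ there is a smooth $\beta:[0,\infty)\to[0,1]$ which equals $1$ near $0$, vanishes for $s\geq s_0$, and satisfies $|s\beta'|+|s^2\beta''|\leq\eta$. The parameters $\eta$ and $s_0$ will always be chosen small, after the other constants in the formula where $\beta$ appears.

\begin{lem}\label{sweep}
A domain with two-convex boundary which carries a two-convex function $w$ is sweepable. In particular every two-convex domain in $\R^{n+1}$ is sweepable.
\end{lem}

\begin{proof}
Let $d$ be the distance to $\partial K$. For large $\Lambda$, the function $\sigma=e^{-\Lambda d}-1$ is two-convex on a collar of $\partial K$. Scale $w$ so that $|w|\leq\frac1{10}$. For large $C$, the first entry of $\rmax(C\sigma,w-1)$ drops out away from the collar, and this is a two-convex defining function. In $\R^{n+1}$ take $w=|x|^2$.
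\end{proof}

The next lemma is the only place where the flow enters. We use White's theorem \cite[section 11]{Whi}: if $K_t$ is the level set flow of a mean convex domain in a $3$-manifold and $\bigcap_tK_t$ is nonempty, then its boundary consists of smooth closed minimal surfaces. The duality in the proof is in the spirit of Harvey and Lawson \cite{HL}.

\begin{lem}\label{nomin}
A mean convex domain $K$ in a $3$-manifold is sweepable if and only if it contains no closed minimal surface.
\end{lem}

\begin{proof}
A two-convex function is strictly subharmonic on minimal surfaces, which gives one direction. Suppose now that $K$ is not sweepable. By lemma \ref{sweep} and the Hahn--Banach theorem, there is a probability measure $\mu$ on the bundle of $2$-planes over $K$ with $\int\tr_P\nabla^2w\,d\mu=0$ for all smooth $w$. Let $S\subset K$ be the projection of its support.

We claim that if $u|_S$ has a local maximum at $x$, then $u$ is not level two-convex at $x$. Otherwise, after subtracting $\dist(\cdot,x)^4$ and exponentiating, we may assume that the maximum is strict and that $u$ is two-convex near $x$. Let $\chi$ be convex, zero on $(-\infty,u(x)-\epsilon]$, and with $\chi'>0$ elsewhere. For small $\epsilon$ we can cut off $\chi\circ u$ to a function $w$ with $\tr_P\nabla^2w\geq0$ on $S$, strictly near $x$. This contradicts the choice of $\mu$.

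Let $M_t$ be a smooth closed mean curvature flow on a compact time interval, disjoint from $S$ at time $0$. Near $M_t$ the distance $d$ to it satisfies $\partial_td-\Delta d\geq-Cd$. Fix a small $\delta>0$, and suppose there is a first time at which $d=\delta e^{-(C+1)t}$ at some $x\in S$. There $\partial_td\leq-(C+1)d$, so $\Delta d<0$. Thus $-d$ is level two-convex at $x$, against the claim.

Hence the constant family $S$ avoids smooth flows, and so $S\subset K_t$ for all $t$. White's theorem now gives a closed minimal surface in $K$.
\end{proof}

\section{Surrounding the spine in families}

In this section we show that $\cP(N)\hookrightarrow\cF(N)$ is a weak equivalence, which completes the proof of theorem \ref{hprinciple}. Consider a family in $\cF(N)$ parameterized by a disc $A$, which lies in $\cP(N)$ over $\partial A$. We must deform it into $\cP(N)$, keeping it there over $\partial A$. Pulling back by a family of embeddings, we regard it as a fixed manifold $K$ with metrics $g_a$ and admissible functions $\rho_a$, $a\in A$.

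\subsection{Preparing the family}\label{prep}

We first arrange that $\rho_a$ is two-convex at its critical points. Drop the index $a$, and write $X=\nabla\rho$ and $S=\nabla^2\rho$. By compactness there is $\delta>0$ such that the second smallest eigenvalue of $S$ is at least $2\delta$ at all critical points. Let $\theta:\R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,\delta]$ and to $1$ on $[2\delta,\infty)$. With a slow cutoff $\beta$, set
\[
\rho^t=\rho+t\,\beta(|X|)\,\langle\theta(S)X,X\rangle,\qquad 0\leq t\leq\Lambda .
\]
Since $\theta(S)S\geq0$, we have $X\rho^t\geq(1-C\Lambda(s_0+\eta))|X|^2$. So the critical points do not change. At these points the Hessian becomes $S+2t\theta(S)S^2$, which is two-convex at $t=\Lambda$ if $\Lambda$ is large. We multiply $t$ by a cutoff in $a$ which vanishes on $\partial A$ and equals $1$ outside the open set where $\rho_a$ is already two-convex.

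Next, degenerate critical points of admissible functions have corank one. By Thom's transversality theorem, after a small perturbation they are all of type $A_j$ with $j\leq\dim A+1$. So we may assume that \emph{every $\rho_a$ has finitely many critical points}. We do not assume that $\rho_a$ is Morse.

\subsection{Thin two-convex neighborhoods}

Fix one such function $\rho$, with critical set $Z$ and gradient $X$. Let $\Phi_t$, $t\geq0$, be the flow of $-X$, which maps $K$ into itself. The \emph{spine} is the compact set
\[
\Gamma=\bigcap_{t\geq0}\Phi_t(K).
\]
It consists of $Z$ and the trajectories of $X$ which converge to a point of $Z$ in forward time.

Let $\cL(\rho)$ be the set of $f\in C^\infty(K)$ such that
\begin{enumerate}
\item $Xf>0$ on $K\setminus Z$;
\item near each point of $Z$, and near $\partial K$, $f=\chi\circ\rho$ for some smooth $\chi$ with $\chi'>0$.
\end{enumerate}
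Such an $f$ is two-convex near $Z$. If it is negative on $Z$, then it is negative on $\Gamma$.

\begin{prop}\label{key}
Let $f_0\in\cL(\rho)$ be two-convex on a compact set $E\subset K$, possibly empty. Let $U\subset\operatorname{int}K$ be an open neighborhood of $\Gamma$. Then there is $f\in\cL(\rho)$ which is two-convex on $E\cup\{f\leq0\}$ and satisfies
\[
Z\subset\{f<0\},\qquad\{f\leq0\}\subset U.
\]
\end{prop}

\begin{proof}
We add the points of $Z$ to the negative set one at a time. Suppose that $f\in\cL(\rho)$ is two-convex on $E\cup\{f\leq0\}$, that $\{f\leq0\}\subset U$, and that $f\neq0$ on $Z$. To start, take $f_0$ plus a large constant. Let $c=f(p)$ be the least positive value of $f$ on $Z$.

We will construct $f^+$ with the same properties, which is negative at $p$ and has the same sign as $f$ at the other points of $Z$. It suffices that $f^+$ be $C^2$ and satisfy (2), since it can then be smoothed away from $Z\cup\partial K$.

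\medskip
\emph{Step 1: an invariant arc.} If $\nabla^2\rho(p)$ is positive definite, let $V=\{p\}$. Otherwise exactly one of its eigenvalues is nonpositive. The stable or center manifold theorem \cite{HPS} then gives a $C^6$ arc through $p$ which is tangent to $X$, and tangent at $p$ to the corresponding eigenvector. The function $f$ is strictly monotone on each half of this arc.

Choose $\delta>0$ small, so that in particular $f$ has no critical value in $[-3\delta,c)$. Prolong each half on which $f<c$ along its trajectory, down to the level $-3\delta$. Stop each half on which $f>c$ at the level $c+3\delta$. Call the resulting compact arc $V$.

The descending halves lie in $\Gamma$ and the ascending halves are close to $p$. So $V\subset U$ and $V\cap Z=\{p\}$, and $f$ is two-convex at $p$ and at the endpoints of $V$. Write $r=\dist(\cdot,V)$.

\medskip
\emph{Step 2: two-convexity along $V$.} Let $\zeta\geq0$ be a smooth function which vanishes near $Z$ and near the endpoints of $V$, and equals $1$ at the points of $V$ where $f$ is not two-convex. With a slow cutoff $\beta$, replace $f$ by
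\[
f+\Lambda\zeta\beta(r)r^2 .
\]
Along $V$ this adds to the Hessian $2\Lambda\zeta$ times the projection normal to $V$. So the new function is two-convex on $V$ for large $\Lambda$.

The added term is nonnegative and arbitrarily small in $C^1$, and its Hessian is at least $-C\Lambda(\eta+s_0)$. Hence the earlier properties persist. We may therefore fix a tube $T=\{r\leq r_0\}\subset U$, with $r_0$ small, on which $f$ is two-convex and which meets $Z$ only in $p$.

\medskip
\emph{Step 3: a funnel about $V$.} Work in the set $R=\{-2\delta\leq f\leq c+2\delta\}\setminus V$, which stays away from the endpoints of $V$. On $T\cap R$, let $e$ be the parallel transport of the unit tangent of $V$ along normal geodesics. Let $\Pi$ be the orthogonal projection onto $\{\nabla r,e\}^\perp$. If $V=\{p\}$ we omit $e$. Then
\[
\nabla^2r=r^{-1}\Pi+O(1),\qquad Xr=O(r).
\]

Near $p$, the Hessian of $\rho$ is positive in the directions normal to $V$, and $X$ is tangent to $V$. So there $Xr\geq c_0r$ and $|\Pi X|\leq Cr$ for some $c_0>0$, and $\nabla f$ is a positive multiple of $X$. On the rest of $T\cap R$ we have $|\langle\nabla f,e\rangle|\geq c_0$. In both cases, every vector $Y=\nabla f+t\nabla r$ with $t\geq0$ is nonzero and satisfies
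\[
|(1-\Pi)Y|^2\geq2\kappa|Y|^2
\]
for a fixed $\kappa\in(0,\frac12)$. The projection $1-\Pi$ has rank at most two. Therefore
\begin{equation}\label{angle}
\tr_P\Pi\geq2\kappa\qquad\text{for every $2$-plane }P\perp Y .
\end{equation}
The constant $\kappa$ remains valid when $r_0$ is decreased.

Let $\xi$ be a cutoff equal to $1$ on $[0,r_0/2]$ and to $0$ near $[r_0,\infty)$. For $0<\epsilon'\ll\epsilon\ll1$, define
\[
F=f+\psi(r),\qquad\psi'(r)=\xi(r)\big(\epsilon r^{-\kappa}+\epsilon'r^{-1}\big),\qquad\psi(r_0)=0 .
\]
Thus $F\leq f$, $F=f$ outside $T$, and $F\to-\infty$ at $V$.

We claim that $F$ is level two-convex on $T\cap R$. Where $r\geq r_0/2$ this is clear, since $\psi$ is small in $C^2$ there. Where $r\leq r_0/2$, for $P\subset\ker dF$ we compute
\begin{align*}
\tr_P\nabla^2\psi(r)={}&\epsilon r^{-\kappa-1}\big(\tr_P\Pi-\kappa|\nabla^Pr|^2+O(r)\big)\\
&+\epsilon'r^{-2}\big(\tr_P\Pi-|\nabla^Pr|^2+O(r)\big).
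\end{align*}
By \eqref{angle}, the first bracket is at least $\kappa/2$ if $r_0$ is small.

Since $\nabla^Pr=-\nabla^Pf/\psi'$, the second bracket is positive wherever $\psi'\geq C_1:=\kappa^{-1/2}\max|\nabla f|$. At the remaining points $r\geq(\epsilon/C_1)^{1/\kappa}$, so the first term dominates the second once $\epsilon'$ is small compared with $\epsilon$. As $f$ is two-convex on $T$, the claim follows.

We also have $XF=Xf+\psi'Xr>0$ on $R\setminus Z$. Indeed, near $p$ both terms are positive. On the rest of $T\cap R$ the first is bounded below and the second is $O(\epsilon)$.

\medskip
\emph{Step 4: assembling $f^+$.} Set
\[
u_1=e^{\Lambda F}-1,\qquad u_2=\lambda f-\tfrac12,\qquad u_3=\Lambda'(f-c-\tfrac\delta2).
\]
Here $\lambda>0$ is so small that $|\lambda f|\leq\frac1{10}$. The constant $\Lambda$ is so large that $e^{-\Lambda\delta}<\frac1{10}$, and that $u_1$ is two-convex on the compact set
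\[
R\cap\{F\geq-\delta\}\cap\big(E\cup\{f\leq0\}\cup T\big).
\]
Finally, $\Lambda'$ is so large that $u_3\leq-1$ on $\{f\leq c\}$ and $u_3\geq u_1+1$ on $R\cap\{f\geq c+\delta\}$.

Put $f^+=\rmax(u_1,u_2,u_3)$ on $R$ and $f^+=\rmax(u_2,u_3)$ elsewhere. The entry $u_1$ drops out where $F\leq-\delta$, hence near $V$ and where $f\leq-\delta$. It also drops out where $f\geq c+\delta$. So $f^+$ is $C^2$.

By \eqref{rmax}, $f^+$ satisfies (1) and (2), and it is two-convex on $E\cup\{f\leq0\}\cup T$. Moreover
\[
\{f^+\leq0\}\subset\{f\leq0\}\cup T\subset U .
\]
At $p$, and at the points of $Z$ where $f<0$, we have $f^+=u_2<0$. At each other point of $Z$, either $u_1$ or $u_3$ is positive. This completes the induction.
\end{proof}

\subsection{Proof of theorem \ref{hprinciple}}

We return to the family, and write $Z_a$ and $\Phi^a_t$ for the objects associated with $(g_a,\rho_a)$.

Every $f\in\cL(\rho_{a_0})$ extends to a smooth family $f_a\in\cL(\rho_a)$ for $a$ near $a_0$. To see this, near each point of $Z_{a_0}$ and near $\partial K$, where $f=\chi\circ\rho_{a_0}$, add to $f$ a cutoff times $\chi\circ\rho_a-\chi\circ\rho_{a_0}$. Then $f_a=\chi\circ\rho_a$ on fixed neighborhoods of these sets, which contain $Z_a$. Elsewhere (1) persists by continuity.

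We apply proposition \ref{key} twice. The first time, take $f_0=\rho_{a_0}$ and $E=\emptyset$. The resulting function is two-convex on $\Phi^{a_0}_\tau(K)$ for large $\tau$, and this persists for nearby parameters. By compactness of $A$ there is a single $\tau>0$ such that, for every $a$, some element of $\cL(\rho_a)$ is two-convex on
\[
K'_a=\Phi^a_\tau(K).
\]

The second time, take this element as $f_0$, with $E=K'_{a_0}$ and $U=\operatorname{int}K'_{a_0}$. If $a_0\in\partial A$, take instead $f_0=\rho_{a_0}$ and $E=K$, with the same $U$. After extending to nearby parameters and multiplying by constants, we obtain a finite open cover $\{A_j\}$ of $A$ and uniformly bounded families $h_{j,a}\in\cL(\rho_a)$, $a\in A_j$, such that:
\begin{itemize}
\item $h_{j,a}<-1$ on $Z_a$, and $\{h_{j,a}\leq0\}\subset\operatorname{int}K'_a$;
\item $h_{j,a}$ is two-convex on $K'_a$, and on all of $K$ if $a\in\partial A$.
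\end{itemize}

Choose smooth functions $s_j\geq0$ on $A$ with $\min_js_j(a)=0$ for every $a$, such that $s_j$ is a very large constant outside a compact subset of $A_j$. Define
\[
h_a=\rmax\big(h_{j,a}-s_j(a)\ :\ a\in A_j\big).
\]
The $j$th entry drops out before $a$ leaves $A_j$, so $h_a$ is smooth in $a$. By \eqref{rmax}, $h_a\in\cL(\rho_a)$, and it is two-convex on $K'_a$, and on $K$ if $a\in\partial A$. It is negative on $Z_a$, and $\{h_a\leq0\}\subset\operatorname{int}K'_a$. Let $b_a>0$ be its value on $\partial K$.

Now deform $\rho_a$ linearly to $h_a-b_a$. The critical set stays equal to $Z_a$, and the Hessians there are positive multiples of those of $\rho_a$. Then pass through the pairs
\[
\big(\{h_a\leq tb_a\},\ h_a-tb_a\big),
\]
with $t$ going from $1$ to $0$. This homotopy lies in $\cF(N)$, ends in $\cP(N)$, and stays in $\cP(N)$ over $\partial A$. \qed

\section{Proofs of the main theorems}

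\subsection{Balls and solid tori}

We prove theorem \ref{spheres}. Let $\cC_0=N$, and let $\cC_1$ be the space of embedded circles in $N$. For $j=0,1$, let $\cP_j$ and $\cF_j$ be the parts of $\cP(N)$ and $\cF(N)$ where the domain has first Betti number $j$. Its fundamental group is then free of rank $j$. Constants which need only be large or small are chosen continuously, by partitions of unity.

If $r$ is the distance to $z\in\cC_j$, then $r^2$ is two-convex near $z$. So for small $\delta=\delta(z)$ we have a map
\[
\tube:\cC_j\to\cP_j,\qquad z\mapsto(\{r\leq\delta\},\,r^2-\delta^2).
\]
We will show that it is a weak equivalence.

For $\tilde g=e^{2u}g$, and with $\nabla^\perp$ the part of the gradient normal to $P$, the standard formulas are
\begin{align*}
\widetilde{\sec}(P)&=e^{-2u}\big(\sec(P)-\tr_P\nabla^2u-|\nabla^\perp u|^2\big),\\
\widetilde{\tr}_P\tilde\nabla^2v&=e^{-2u}\big(\tr_P\nabla^2v+2\langle\nabla^\perp u,\nabla^\perp v\rangle\big).
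\end{align*}
The principal curvatures of $\partial K$ become $e^{-u}(\kappa_i+\partial_\nu u)$. Given $(K,\rho)\in\cP_j$, take $u=\Lambda\rho$ with $\Lambda$ large. Then $(K,\tilde g)$ has negative curvature and strictly convex boundary, and $\rho$ is two-convex for $\tilde g$ as well.

If $j=0$, let $\core(K,\rho)$ be the center of mass of $(K,\tilde g)$. If $j=1$, let it be the unique closed geodesic generating $\pi_1(K)$. This geodesic is embedded, since it is the quotient of the common axis of all nontrivial deck transformations. In both cases the core lies in the interior and depends continuously on $(K,\rho)$. So we have a map $\core:\cP_j\to\cC_j$.

\medskip
\emph{The map $\core\circ\tube$ is homotopic to the identity.} For $j=0$, join the two points by a geodesic in the small ball. For $j=1$, let $w$ be the function on the tube which is linear on the normal discs and whose gradient along $z$ is the curvature vector of $z$. After increasing $\Lambda$, all the metrics $e^{2(\Lambda\rho+tw)}g$, $0\leq t\leq1$, have negative curvature and strictly convex boundary. Their closed geodesics give the homotopy, because $z$ is a geodesic when $t=1$.

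\medskip
\emph{The map $\tube\circ\core$ is homotopic in $\cF_j$ to the inclusion.} Let $q$ be the squared $\tilde g$-distance to the core. By comparison geometry in the universal cover, $q$ is smooth, and its $\tilde g$-Hessian is nonnegative with kernel of dimension at most one. So $q$ is two-convex for $\tilde g$. It has no critical points off the core, and $\partial_\nu q>0$ by strict convexity of the boundary.

For large $\Lambda'$, the function
\[
q'=\rmax(\Lambda'\rho,\ q-\max q-1)
\]
is therefore a defining function of $K$, two-convex for $\tilde g$, whose critical set is the core. The linear path from $\rho$ to $q'$ consists of functions which are two-convex for $\tilde g$. They are admissible, because admissibility does not depend on the metric.

Now shrink $K$ through the sublevel sets of $q'$ to a small neighborhood of the core. There, interpolate between small sublevel sets of $q$ and of $r^2$. Both functions have a minimum along the core which is nondegenerate in the normal directions, so no other critical points appear. After adjusting the radius we arrive at $\tube(\core(K,\rho))$.

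\medskip
By theorem \ref{hprinciple}, the inclusion $\cP_j\to\cF_j$ is a weak equivalence. The two homotopies then show that $\tube$ is one too, and hence $\cM_j(N)\simeq\cC_j$.

A closed connected two-convex hypersurface in $\R^{n+1}$ bounds a sweepable domain by lemma \ref{sweep}. This domain is a ball with $j$ one-handles attached, so its boundary is a sphere exactly when $j=0$. This proves theorem \ref{spheres}. \qed

\subsection{Handlebodies in dimension three}

For a $3$-dimensional handlebody $K$, let $\cF(K)$ be the space of its admissible defining functions. The forgetful map $\cF(N)\to\cH(N)$ is a fiber bundle with these fibers. By lemma \ref{nomin} and theorem \ref{hprinciple}, theorem \ref{main} follows from the next statement.

\begin{prop}\label{contractible}
The space $\cF(K)$ is weakly contractible for every handlebody $K$.
\end{prop}

We induct on the genus $\gamma$ of $K$. By Hatcher's theorem \cite{Hat}, the space of smooth balls in $\R^3$ is contractible. We have just shown that the total space of the bundle over it is weakly contractible. Hence so is the fiber, which is the case $\gamma=0$.

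Now let $\gamma\geq1$, and assume the proposition for smaller genus. Homology is taken with coefficients in $\mathbb Z_2$. By a \emph{disc} we mean a smooth embedding $e:(D^2,\partial D^2)\to(K,\partial K)$, transverse to $\partial K$, with nonzero class in $H_2(K,\partial K)$. We do not identify isotopic discs.

Let $\cD_k$ be the set of ordered $(k+1)$-tuples of pairwise disjoint discs. These form a semi-simplicial set $\cD_\bullet$. The following lemma is the usual surgery argument for disc complexes \cite{McC,Cho}.

\begin{lem}\label{discs}
The realization $\|\cD_\bullet\|$ is contractible.
\end{lem}

\begin{proof}
Take a finite subcomplex, and a disc $e_*$ transverse to all its vertices. Consider all the subdiscs of $e_*$ cut off by a component of its intersection with a vertex. If there are any, choose one which is minimal under inclusion. Call it $\Delta$, and say it is cut off by the vertex $e$. By minimality, $\Delta$ meets $e$ only in the curve cutting it off, and misses every vertex disjoint from $e$.

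Surger $e$ along $\Delta$. The result is two discs, or a disc and a sphere, and their classes add up to that of $e$. Since $H_2(K)=0$, one of the resulting discs $e'$ has nonzero class. After a small push, $e'$ is disjoint from $e$ and from all the neighbors of $e$ in the subcomplex. It also meets $e_*$ in fewer components than $e$ does.

The simplices $(\dots,e,e',\dots)$ give a homotopy of the subcomplex which replaces $e$ by $e'$. After finitely many steps all vertices miss $e_*$, and we can cone off to $e_*$.
\end{proof}

For $\sigma\in\cD_k$, let $\cF_\sigma\subset\cF(K)$ be the open set of functions $\rho$ such that $\rho\circ e$ has positive definite Euclidean Hessian on $D^2$ for each $e$ in $\sigma$.

\begin{lem}\label{cut}
Each $\cF_\sigma$ is weakly contractible.
\end{lem}

\begin{proof}
We begin with an observation, valid on any domain. Let $\rho_a$ be a compact family of admissible defining functions, let $\tau$ be any defining function, and let $\beta$ be a slow cutoff of the distance to the boundary. Then
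\begin{equation}\label{collar}
(1-t\beta)\rho_a+t\beta\tau,\qquad0\leq t\leq1,
\end{equation}
has no critical points in the support of $\beta$, because $(\tau-\rho_a)\,d\beta=O(\eta)$. So the family can be deformed to agree with $\tau$ near the boundary, with no change where it agrees with $\tau$ already.

Now let $\rho_a$ be a compact family in $\cF_\sigma$. Extend the discs of $\sigma$ to disjoint collars $D^2\times[-2,2]$, with coordinates $(y,z)$ and with $\partial D^2\times[-2,2]\subset\partial K$. Take them so thin that every $\rho_a$ has positive definite Hessian in $y$ on them. Any defining function with this property is admissible on the collars.

Fix a defining function $\tau$ of $K$ which equals $|y|^2-1$ on the collars. Interpolating with a cutoff in $z$, we deform the family so that $\rho_a=\tau$ for $|z|\leq1$. By \eqref{collar} we may also assume that $\rho_a=\tau$ near $\partial K$. For small $\epsilon>0$, the set $\{\rho_a\geq-3\epsilon\}$ is then a collar of $\partial K$ without critical points. It is independent of $a$, and $\rho_a=\tau$ on it.

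On $|z|\leq1$, deform $\rho_a$ linearly to $b(z)(|y|^2-1)$. Here $b$ is even, $b(0)=\epsilon$, $b'>0$ on $(0,\frac12)$, and $b=1$ on $[\frac12,1]$. The critical values in these regions are now $-\epsilon$ and $-1$. So
\[
K^-=\{\rho_a\leq-2\epsilon\}
\]
is a smooth sublevel set which is independent of $a$ and disjoint from the discs. The functions $\rho_a$ all agree outside $K^-$ and near $\partial K^-$.

The set $K^-$ is diffeomorphic to $K$ cut along $\sigma$. Since the discs are nonseparating, its components are handlebodies of genus less than $\gamma$. By induction, the family $\rho_a+2\epsilon$ on $K^-$ is null-homotopic through admissible defining functions. By \eqref{collar} the null-homotopy can be taken constant near $\partial K^-$. It therefore extends to a null-homotopy in $\cF_\sigma$.

Applying the same construction to $\tau$ alone, and filling in $K^-$ with an admissible function, shows that $\cF_\sigma$ is nonempty.
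\end{proof}

It remains to find such discs coherently in a family. Let $\rho_a\in\cF(K)$ be parameterized by a sphere $A$. As in section \ref{prep}, we may assume that each $\rho_a$ has finitely many critical points. Fix a metric on $K$, and let $\Phi^a$ be the downward gradient flow of $\rho_a$.

For a disc $e$, let $A_e$ be the set of $a\in A$ such that $\rho_a\in\cF_{(e)}$ and some regular value $t$ of $\rho_a$ has the following two properties:
\begin{enumerate}
\item[(i)] the map $H_1(\{\rho_a\leq t\})\to H_1(K)$ is not onto;
\item[(ii)] the flow $\Phi^a$ carries all of $e$ into $\{\rho_a<t\}$.
\end{enumerate}
The set $A_e$ is open.

\begin{lem}\label{cone}
Let $a\in A$, and let $e_1,\dots,e_l$, $l\geq0$, be discs with $a\in A_{e_i}$. Then there is a disc $e$, disjoint from all the $e_i$, with $a\in A_e$.
\end{lem}

\begin{proof}
Drop the index $a$. Since $\gamma\geq1$, there is a critical value $c$ such that (i) holds for regular $t<c$ and fails for regular $t>c$. The set
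\[
W=\{x:\rho(\Phi_s(x))\geq c\text{ for all }s\geq0\}
\]
is compact. By (i) and (ii), each $e_i$ misses $W$. So it suffices to find $e$ in an arbitrarily small neighborhood of $W$.

By the center-stable manifold theorem \cite{HPS}, at most two trajectories of $\nabla\rho$ converge to each critical point in forward time. Choose $t<c$ with no critical value in $[t,c)$. Let $G$ be the finite graph formed by the critical points of value $c$ and the trajectories descending from them to the level $t$.

For $t'$ slightly above $c$, the flow carries $\{\rho\leq t'\}$ into any given neighborhood of the finite complex $\{\rho\leq t\}\cup G$. So the first homology of this complex maps onto $H_1(K)$. By (i), it contains a cycle which runs along some edge $\ell$ of $G$ an odd number of times. Let $p$ be the critical point at the top of $\ell$.

Pick $x\in\ell$ close to $p$, at a level $t_0\in(t,c)$. Choose coordinates $y$ centered at $x$ on a small disc $B\subset\{\rho=t_0\}$, and extend them to be constant along trajectories. If $B$ is small, the upward trajectories from $B\setminus\{x\}$ converge to no critical point, so they all reach $\partial K$. Consider the surface
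\[
|y|=R(\rho),\qquad t_0\leq\rho\leq0,
\]
where $R(s)=\sqrt{s-t_0}$ near $t_0$, and $R$ is smooth, positive and small on $(t_0,0]$. It is a smooth properly embedded disc. It has a parameterization $e$ with $\rho(e(v))=t_0(1-|v|^2)$.

This disc meets $\{\rho\leq t\}\cup G$ only at $x$, transversally. So it has odd intersection number with our cycle, and its class is nonzero. Any value in $(t_0,c)$ satisfies (i) and (ii). Hence $a\in A_e$.

Finally, let $x\to p$ and $\operatorname{diam}B\to0$. Suppose that points $x_k$ of the corresponding discs converge to some $x_\infty\notin W$. The flow takes $x_\infty$ below the level $c$ in finite time. So for large $k$ it takes $x_k$ to the corresponding $B$ in bounded time. In the limit, $x_\infty$ reaches the critical point $p$ in finite time. Thus $x_\infty=p\in W$, a contradiction.
\end{proof}

\begin{proof}[Proof of proposition \ref{contractible}]
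For $\sigma\in\cD_k$, let $A_\sigma$ be the intersection of the sets $A_e$ with $e$ in $\sigma$. Form the semi-simplicial spaces
\[
X_k=\bigsqcup_{\sigma\in\cD_k}A_\sigma,\qquad Y_k=\bigsqcup_{\sigma\in\cD_k}\cF_\sigma .
\]
They are augmented over $A$ and $\cF(K)$ respectively, and $a\mapsto\rho_a$ defines a map $X_\bullet\to Y_\bullet$ compatible with the augmentations.

A levelwise weak equivalence of semi-simplicial spaces induces a weak equivalence of realizations \cite[Theorem 2.2]{ERW}. So lemmas \ref{discs} and \ref{cut} show that $\|Y_\bullet\|$ is weakly contractible.

Next, $X_\bullet\to A$ is an augmented topological flag complex. That is, $X_k$ is open in the $(k+1)$-fold fiber product of $X_0$ over $A$, and a tuple is a simplex exactly when its pairs are edges. By \cite[Theorem 6.2]{GRW}, the realization of such a complex is weakly equivalent to the base provided that:
\begin{itemize}
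\item $X_0\to A$ is onto and has local sections through every point;
\item any finitely many vertices in one fiber are joined by edges to a further vertex in that fiber.
\end{itemize}
These conditions hold by lemma \ref{cone} and the openness of the sets $A_e$.

Thus $\|X_\bullet\|\to A$ is a weak equivalence, and its composition with $A\to\cF(K)$ factors through $\|Y_\bullet\|$. So $A\to\cF(K)$ is null-homotopic. This proves the proposition, and with it theorem \ref{main}.
\end{proof}

\subsection{Proof of corollary \ref{cor}}

We check that a mean convex domain $K$ contains no closed minimal surface $\Sigma$. When $\operatorname{Ric}\geq0$ this is Frankel's argument. The surface $\Sigma$ cannot touch $\partial K$, and the second variation of a shortest geodesic from $\partial K$ to $\Sigma$ contradicts $H>0$.

In the Gaussian case $\Sigma$ is a self shrinker. Let $p\in\partial K$ and $q=p-\ell\nu\in\Sigma$ realize the Euclidean distance $\ell\geq0$, with $\nu$ the outward normal at $p$. The translate $\Sigma+\ell\nu$ touches $\partial K$ from inside at $p$. Hence
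\[
H_{\partial K}(p)\leq H_\Sigma(q)=\tfrac12\langle q,\nu\rangle\leq\tfrac12\langle p,\nu\rangle,
\]
against shrinker mean convexity.

So theorem \ref{main} gives the first assertion and item (1). Item (2) follows from theorem \ref{spheres}.

For item (3), the first eigenfunction $u>0$ of the Jacobi operator $L=\Delta-\frac12\langle x,\nabla\cdot\rangle+|A|^2+\frac12$ of a closed shrinker satisfies $Lu>0$. So the inward graphs of $su$ are shrinker mean convex for all small $s>0$. By the unknottedness theorem \cite{MW,Mra}, the domains obtained in this way from two shrinkers of the same genus are isotopic. Now apply item (1). \qed

\section{Concluding remarks}

Theorem \ref{main} uses Hatcher's theorem and does not reprove it. Theorems \ref{spheres} and \ref{hprinciple} use neither Hatcher's theorem nor the flow.

The restriction to dimension three in theorem \ref{main} is necessary. By Watanabe's theorem \cite{Wat}, the space of all smooth balls in $\R^4$ is not contractible, while by theorem \ref{spheres} the subspace of two-convex ones is. In dimensions above three, theorem \ref{hprinciple} still shows that the homotopy type of $\cM(N)$ does not depend on the metric. We have not identified this homotopy type when the first Betti number is at least two.

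Our results concern compact domains. For the asymptotically conical shrinkers of \cite{Mra,Mra2}, one would like to know the homotopy type of the space of noncompact shrinker mean convex domains with given ends. The constructions of section 3 take place near the spine, but the compactness used to glue them would have to be replaced by uniform control at infinity. We leave this open.

\begin{thebibliography}{99}

\bibitem{ABB} Stephanie Alexander, I. David Berg, and Richard Bishop. \textit{Geometric curvature bounds in Riemannian manifolds with boundary}. Trans. Amer. Math. Soc. 339 (1993), 703--716.

\bibitem{BK} Richard Bamler and Bruce Kleiner. \textit{Ricci flow and contractibility of spaces of metrics}. arXiv:1909.08710.

\bibitem{BHH} Reto Buzano, Robert Haslhofer, and Or Hershkovits. \textit{The moduli space of two-convex embedded spheres}. J. Differential Geom. 118 (2021), 189--221.

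\bibitem{BHH2} Reto Buzano, Robert Haslhofer, and Or Hershkovits. \textit{The moduli space of two-convex embedded tori}. Int. Math. Res. Not. (2019), 392--406.

\bibitem{BM} Reto Buzano and Sylvain Maillot. Preprint on the moduli spaces of mean convex spheres and Heegaard tori in three-manifolds.

\bibitem{Cho} Sangbum Cho. \textit{Homeomorphisms of the 3-sphere that preserve a Heegaard splitting of genus two}. Proc. Amer. Math. Soc. 136 (2008), 1113--1123.

\bibitem{CF} Sabine Chu and Giada Franz. \textit{Unknottedness of free boundary minimal surfaces and self-shrinkers}. arXiv:2412.16785.

\bibitem{CE} Kai Cieliebak and Yakov Eliashberg. \textit{From Stein to Weinstein and Back}. Amer. Math. Soc. Colloq. Publ. 59, 2012.

\bibitem{Dem} Jean-Pierre Demailly. \textit{Complex Analytic and Differential Geometry}. Online book, 2012.

\bibitem{ERW} Johannes Ebert and Oscar Randal-Williams. \textit{Semisimplicial spaces}. Algebr. Geom. Topol. 19 (2019), 2099--2150.

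\bibitem{GRW} S{\o}ren Galatius and Oscar Randal-Williams. \textit{Stable moduli spaces of high-dimensional manifolds}. Acta Math. 212 (2014), 257--377.

\bibitem{Gro} Mikhael Gromov. \textit{Sign and geometric meaning of curvature}. Rend. Sem. Mat. Fis. Milano 61 (1991), 9--123.

\bibitem{HL} Reese Harvey and Blaine Lawson. \textit{Geometric plurisubharmonicity and convexity: an introduction}. Adv. Math. 230 (2012), 2428--2456.

\bibitem{Hat} Allen Hatcher. \textit{A proof of the Smale conjecture, $\mathrm{Diff}(S^3)\simeq O(4)$}. Ann. of Math. 117 (1983), 553--607.

\bibitem{HPS} Morris Hirsch, Charles Pugh, and Michael Shub. \textit{Invariant Manifolds}. Lecture Notes in Math. 583, Springer, 1977.

\bibitem{LM} Blaine Lawson and Marie-Louise Michelsohn. \textit{Embedding and surrounding with positive mean curvature}. Invent. Math. 77 (1984), 399--419.

\bibitem{Mar} Fernando Cod\'a Marques. \textit{Deforming three-manifolds with positive scalar curvature}. Ann. of Math. 176 (2012), 815--863.

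\bibitem{McC} Darryl McCullough. \textit{Virtually geometrically finite mapping class groups of 3-manifolds}. J. Differential Geom. 33 (1991), 1--65.

\bibitem{Mra} Alexander Mramor. \textit{An unknottedness result for noncompact self shrinkers}. arXiv:2005.01688.

\bibitem{Mra2} Alexander Mramor. \textit{An unknottedness result for self shrinkers with multiple ends}. arXiv:2011.09373.

\bibitem{Mra3} Alexander Mramor. \textit{A finiteness theorem via the mean curvature flow with surgery}. J. Geom. Anal. 28 (2018).

\bibitem{MW} Alexander Mramor and Shengwen Wang. \textit{On the topological rigidity of compact self shrinkers in $\R^3$}. arXiv:1708.06581.

\bibitem{Pal} Richard Palais. \textit{Homotopy theory of infinite dimensional manifolds}. Topology 5 (1966), 1--16.

\bibitem{Sha} Ji-Ping Sha. \textit{$p$-convex Riemannian manifolds}. Invent. Math. 83 (1986), 437--447.

\bibitem{Wat} Tadayuki Watanabe. \textit{Some exotic nontrivial elements of the rational homotopy groups of $\mathrm{Diff}(S^4)$}. arXiv:1812.02448.

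\bibitem{Whi} Brian White. \textit{The size of the singular set in mean curvature flow of mean-convex sets}. J. Amer. Math. Soc. 13 (2000), 665--695.

\bibitem{Wu} Hung-Hsi Wu. \textit{Manifolds of partially positive curvature}. Indiana Univ. Math. J. 36 (1987), 525--548.

\end{thebibliography}

\end{document}
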